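\documentclass[notitlepage,11pt]{article}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\f{\varphi}
\def\eps{\varepsilon}
\def\Ds{\left(-\Delta\right)^{\!s}\!}
\def\Ht{\widetilde H^s(\Omega)}
\def\supp{\operatorname{supp}}
\def\tr{\operatorname{tr}}
\def\proof{\noindent{\textbf{Proof. }}}
\def\QED{\hfill {$\square$}\goodbreak \medskip}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Definition}[Theorem]{Definition}

\begin{document}

\title{Optimal regularity in variational inequalities\\ for fractional Laplacians of higher order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\footnotesize
We study the obstacle problem for $\Ds$ in a bounded domain of $\R^n$, for every real $s>1$. For $C^2$ obstacles, we prove that the solution is twice differentiable at every point, and we determine exactly where its Hessian is discontinuous. It follows that solutions are of class $C^2$ if $n<2s-1$. This threshold is sharp for every $s>1$, even for real analytic obstacles.
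\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^n$ be a bounded domain, $n\ge1$, and let $s>0$. For an obstacle $\psi$ such that the convex set
$$
K^s_\psi=\{v\in\Ht~|~v\ge\psi\ \text{ a.e. in }\Omega\}
$$
is not empty, we consider the unique solution $u$ to the variational inequality
\begin{equation*}\tag{$\mathcal P(\psi)$}\label{eq:vi}
u\in K^s_\psi~,\qquad \langle\Ds u,v-u\rangle\ge0\quad\forall v\in K^s_\psi.
\end{equation*}
The restriction of $\Ds u$ to $\Omega$ is a nonnegative measure $\mu$, that we call the \emph{reaction}. A right-hand side $f$ can be absorbed in the obstacle, by subtracting from $u$ and $\psi$ the solution to $\Ds\omega=f$ in $\Ht$.

For $s\in(0,1)$, Musina, Nazarov and Sreenadh \cite{MNS} used truncations to prove a Lewy--Stampacchia bound for $\mu$ and the continuity of $u$, under weak assumptions on the data. In that range the optimal regularity for smooth obstacles is $C^{1,s}$, see \cite{Sil,CSS}. These results depend on the maximum principle. For $s>1$ the maximum principle is lost, and $\mu$ may be singular even if $\psi$ is smooth.

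Much less is known for $s>1$. In the biharmonic case $s=2$, Frehse \cite{Fr} proved that $u\in C^{1,1}_{\rm loc}$, and Caffarelli and Friedman \cite{CF} proved that $u\in C^2$ if $n=2$. The optimal regularity in general dimension is listed as an open question in \cite{Al}. A solution that is not $C^2$ was found in \cite{CFT}, but for the problem with two obstacles. Schild \cite{Sc} dealt with polyharmonic operators and thin obstacles, and Danielli, Haj Ali and Petrosyan \cite{DHP} obtained the $C^{1,1}$ regularity for $1<s<2$. The range $s>1$ also governs equilibrium measures of sub-Coulomb Riesz gases, where the lack of a regularity theory is pointed out in \cite{Ro}.

In the present paper we find the optimal regularity for smooth obstacles, for all orders $s>1$ and in all dimensions. \emph{From now on we assume that $s>1$.} Our first theorem replaces the Lewy--Stampacchia bound. For $p=\infty$ it is the $C^{1,1}$ estimate, which is known in the cases just mentioned.

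\begin{Theorem}\label{T:1}
Let $\psi\in C^0(\Omega)$. Assume that $-\Delta\psi\le g$ in the sense of distributions, where $0\le g\in L^p_{\rm loc}(\Omega)$ and $\max\{1,n/2\}<p\le\infty$. Then $u\in W^{2,p}_{\rm loc}(\Omega)$.
\end{Theorem}

The next two theorems are our main results. We put
$$
d=\lfloor n+2-2s\rfloor,
$$
so that $d\le n-1$, and $d\ge1$ if and only if $n\ge 2s-1$.

\begin{Theorem}\label{T:2}
Let $\psi\in C^2(\Omega)$. Then the following facts hold.
\begin{itemize}
\item[$i)$] $\nabla u$ is differentiable at every point of $\Omega$.
\item[$ii)$] The set $\Sigma$ of points where $D^2u$ is discontinuous is
$$
\Sigma=\big\{x\in\supp\mu~|~\dim\ker D^2(u-\psi)(x)\le d\big\}.
$$
\item[$iii)$] If $n<2s-1$, then $\Sigma$ is empty, that is, $u\in C^2(\Omega)$. Otherwise $\Sigma$ is contained in countably many Lipschitz graphs of dimension $d$.
\end{itemize}
\end{Theorem}

\begin{Theorem}\label{T:3}
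Let $\Omega$ be a ball.
\begin{itemize}
\item[$i)$] If $n\ge2s-1$, there is an obstacle $\psi$, real analytic in $\Omega$, such that $u\notin C^2(\Omega)$. If $s$ is an integer, one can require in addition that $\Delta^s\psi=0$.
\item[$ii)$] If $n\ge2s-1$, there is $\psi\in C^\infty(\Omega)$ such that $\mathcal H^d(\Sigma)>0$.
\item[$iii)$] If $2s-2\le n<2s-1$ and $\omega$ is any modulus of continuity, there is $\psi\in C^\infty(\Omega)$ such that, on some ball $B\Subset\Omega$, no multiple of $\omega$ is a modulus of continuity for $D^2u$.
\end{itemize}
\end{Theorem}

\begin{Corollary}
The solution to \ref{eq:vi} is of class $C^2$ for every smooth obstacle if and only if $n<2s-1$.
\end{Corollary}

In particular, the $C^{1,1}$ regularity in \cite{DHP} is optimal for $1<s\le3/2$ as soon as $n\ge2$, and for $3/2<s<2$ as soon as $n\ge3$. In all the other cases with $1<s<2$ it improves to $C^2$. For the polyharmonic operator $(-\Delta)^m$, solutions are always $C^2$ exactly when $n\le 2m-2$. The elementary range $n<2s-2$ is described in Remark \ref{R:low}.

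To prove Theorems \ref{T:1} and \ref{T:2} we follow the potential theoretic approach of \cite{CF,Sc,DHP}, including the nearest point argument behind the classical continuity principle \cite{La}. The Laplacian of the potential was also used in \cite{BCLR}, to bound the dimension of $\mu$ from below. The point here is to take the trace of the Hessian over its own kernel. This is how the number $n+2-2s$ appears.

The main difficulty is part $i)$ of Theorem \ref{T:3}, because an analytic obstacle cannot be adjusted scale by scale. We squeeze the reaction towards a line. On that line the problem becomes, up to small errors, an obstacle problem of order at most one, for which the maximum principle is available. We then tune one parameter so that a gap in the contact set closes exactly at the origin, and this produces a thin cusp. A reduction to a lower dimensional obstacle problem appears in \cite{FRJ} for $s<1$, and a cusp-like point for the Signorini problem was obtained by tuning parameters in \cite{FR}. Our selection of the parameter is a shooting argument of Wa\.zewski type. We do not address the smoothness of the free boundary.

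\bigskip
\small
\noindent{\bf Notation.}
The operator $\Ds$ is the Fourier multiplier $|\xi|^{2s}$. As in \cite{MNS}, $\Ht$ is the space of functions in $H^s(\R^n)$ that vanish outside $\overline\Omega$. We let $L^1_s=L^1(\R^n;(1+|x|)^{-n-2s}dx)$; the operator $\Ds$ maps $L^1_s$ into distributions. We always write
$$
\beta=2s-n .
$$
The symbol $\tr_EH$ denotes the trace of the quadratic form $H$ restricted to a subspace $E$. The letters $c,C$ denote positive constants.
\normalsize

\section{Potentials}\label{S:potentials}

Let $\Phi$ be the fundamental solution of $\Ds$. It is a multiple of $|x|^\beta$, or of $|x|^\beta\log|x|$ if $\beta\in\{0,2,4,\dots\}$. If $\beta>2$, then $\Phi\in C^2(\R^n)$. If $\beta\le2$, we put
$$
k(x)=k(|x|)=|x|^{\beta-2}\quad\text{if }\beta<2~,\qquad k(x)=\log\frac1{|x|}\quad\text{if }\beta=2.
$$
With $\hat x=x/|x|$ we have
$$
-D^2\Phi=c\,k\,\big(I-(2-\beta)\,\hat x\otimes\hat x\big)\quad\text{if }\beta<2~,\qquad
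-D^2\Phi=c\,\big(kI+I-\hat x\otimes\hat x\big)\quad\text{if }\beta=2,
$$
where in the second case we have added to $\Phi$ a suitable multiple of $|x|^2$. Hence, for $0<|x|\le1/3$,
\begin{gather}
|\nabla\Phi|\le C|x|k~,\qquad |D^2\Phi|\le Ck~,\qquad k(x/3)\le Ck(x),\label{eq:k1}\\
-\tr_ED^2\Phi\ge c\,k\qquad\text{for every subspace $E$ with }\dim E>2-\beta.\label{eq:k2}
\end{gather}
Since $s>1$, we have $n>2-\beta$. Thus $k$ is locally integrable, $D^2\Phi$ is also the distributional Hessian of $\Phi$, and (\ref{eq:k2}) applies to $E=\R^n$.

The first lemma is standard.

\begin{Lemma}\label{L:analytic}
If $h\in L^1_s$ and $\Ds h=0$ in an open set $U$, then $h$ is real analytic in $U$.
\end{Lemma}

\proof
Take $\zeta\in C^\infty_0(U)$ with $\zeta=1$ on a ball $B$, and put $T=\Ds(\zeta h)$. In $B$ we have $T=-\Ds((1-\zeta)h)$, which is the integral of $(1-\zeta)h$ against a multiple of $|x-y|^{-n-2s}$. So $T$ is analytic in $B$. Moreover $T=O(|x|^{-n-2s})$ at infinity. Therefore $\Phi*T$ is well defined, and it differs from $\zeta h$ by a polynomial, because their Fourier transforms agree away from the origin. As $\Phi$ is analytic away from the origin, $\Phi*T$ is analytic wherever $T$ is, see \cite{Ho}.
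\QED

\begin{Lemma}\label{L:diff}
Let $\beta\le2$, and let $\nu$ be a finite nonnegative measure supported in a closed ball $B$ of diameter at most $1/6$. Assume that $V=k*\nu$ is bounded in an open ball $B'\subset B$. Then
\begin{itemize}
\item[$i)$] $\nabla(\Phi*\nu)$ is differentiable at every $x\in B'$, with differential $(D^2\Phi*\nu)(x)$;
\item[$ii)$] $\nu(S)=0$ for every Borel set $S\subset B'$ with $\mathcal H^{2-\beta}(S)<\infty$.
\end{itemize}
\end{Lemma}

\proof
For $x\in B'$ put $I(r)=\int_{B_r(x)}k(x-y)\,d\nu(y)$. Since $V(x)<\infty$, we have $\nu(\{x\})=0$ and $I(r)\to0$ as $r\to0$. Hence $\nu(B_r(x))\le I(r)/k(r)=o(r^{2-\beta})$. Claim $ii)$ follows by the usual density comparison.

By (\ref{eq:k1}), the function $\nabla\Phi*\nu$ is continuous in $B'$, and it is the gradient of $\Phi*\nu$. We have to show that
$$
\int\big|\nabla\Phi(x+\xi-y)-\nabla\Phi(x-y)-D^2\Phi(x-y)\xi\big|\,d\nu(y)=o(|\xi|)\quad\text{as }\xi\to0.
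$$
On the set $|y-x|\ge2|\xi|$ the integrand is at most $C|\xi|k(x-y)$, and dominated convergence applies. On $B_{2|\xi|}(x)$, the last two terms contribute at most $C|\xi|I(2|\xi|)$. For the first term we fix $\delta\in(0,1)$ and distinguish whether $|x+\xi-y|<\delta|\xi|$ or not. This gives the bound
$$
C\delta|\xi|V(x+\xi)+C_\delta|\xi|I(2|\xi|).
$$
Since $\delta$ is arbitrary, $i)$ is proved.
\QED

\section{Local formulation}\label{S:local}

\begin{Definition}
Let $B\subset\R^n$ be an open ball, let $P\in C^0(B)$, and let $\nu$ be a finite nonnegative measure with compact support in $\R^n$. The pair $(w,\nu)$ is a local solution in $B$ with datum $P$ if
$$
w=\Phi*\nu+P\ge0\quad\text{in }B~,\qquad w=0\quad\text{on }B\cap\supp\nu.
$$
\end{Definition}

The next two lemmata allow us to pass from \ref{eq:vi} to local solutions and back.

\begin{Lemma}\label{L:local}
Let $\psi\in C^0(\Omega)$, let $B\Subset\Omega$ be a ball, and let $\nu$ be the restriction of $\mu$ to $B$. Then $u=\Phi*\nu+h$ with $h$ analytic in $B$, and $(u-\psi,\nu)$ is a local solution in $B$ with datum $h-\psi$.
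\end{Lemma}

\proof
Testing \ref{eq:vi} with $u+\f$, where $0\le\f\in C^\infty_0(\Omega)$, shows that $\mu$ is indeed a nonnegative measure. By Lemma \ref{L:analytic}, $h=u-\Phi*\nu$ is analytic in $B$. We use this formula to define $u$ at every point of $B$.

The function $\Phi*\nu$ is continuous if $\beta>0$, and superharmonic if $\beta\le0$. In both cases $w=u-\psi$ is lower semicontinuous, and at every point it is the limit of its means over small balls. So $w\ge0$ everywhere in $B$. If $w(x)>0$, then $u\pm\f\in K^s_\psi$ for all small test functions $\f$ supported near $x$. Hence $x\notin\supp\mu$.
\QED

\begin{Lemma}\label{L:converse}
Let $N\le n$, $N<2s$, and write $x=(x',x'')\in\R^N\times\R^{n-N}$. Let $(w,\nu)$ be a local solution in $B_R\subset\R^N$ with smooth datum $P$, and let $\Omega=B_r\subset\R^n$, $r<R$. Then there is $\psi\in C^\infty(\Omega)$ such that the solution to \ref{eq:vi} satisfies
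$$
(u-\psi)(x)=w(x')~,\qquad\mu=\nu\otimes dx''\qquad\text{in }\Omega.
$$
If $P$ is analytic, so is $\psi$. If $s$ is an integer and $\Delta^sP=0$, then $\Delta^s\psi=0$.
\end{Lemma}

\proof
Let $W(x)=(\Phi_N*\nu)(x')$, where $\Phi_N$ is the fundamental solution in $\R^N$. Since $2s>N$, we have $\nu\in H^{-s}(\R^N)$. The function $W$ is continuous, it belongs to $H^s_{\rm loc}\cap L^1_s$, and $\Ds W=\nu\otimes dx''$.

Take $0\le\eta\in C^\infty_0(\R^{n-N})$ with $\eta=1$ for $|x''|\le R$. Then $T=\nu\otimes\eta\,dx''$ is a nonnegative element of $H^{-s}(\R^n)$. Let $u\in\Ht$ satisfy $\langle\Ds u,v\rangle=\langle T,v\rangle$ for all $v\in\Ht$, and put $\psi=u-w=(u-W)-P$. By Lemma \ref{L:analytic}, $\psi$ has the required properties in $\Omega$. Clearly $u\in K^s_\psi$.

Now take $0\le\zeta\in C^\infty_0(B_R)$ with $\zeta=1$ on $\overline\Omega$. The function $\zeta w\in H^s(\R^n)$ is continuous and vanishes on $\supp T$, so $\langle T,\zeta w\rangle=0$. If $v\in K^s_\psi$, then $v-u+\zeta w\ge0$ a.e. in $\R^n$. Hence $\langle T,v-u\rangle\ge0$, that is, $u$ solves \ref{eq:vi}.
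\QED

\begin{Remark}\label{R:low}
If $n<2s-2$, then $\beta>2$. By Lemma \ref{L:local}, $u$ is locally a convolution of $\Phi$ with a finite measure, up to an analytic function. So $u$ is as regular as $\Phi$, and in particular it is $C^2$. Nothing better is true, as $(\Phi+|x|^2,\delta_0)$ is a local solution near the origin.
\end{Remark}

\section{Cusps}\label{S:cusps}

In this section we assume that $2s-1\le n<2s$. Thus $n\ge2$, $\beta\in(0,1]$ and $\Phi=-c|x|^\beta$. We write $x=(t,z)\in\R\times\R^{n-1}$. Constants $C$ depend only on $\beta$ and on some fixed cutoff functions.

Let $L$ be the positive multiple of $(-d^2/dt^2)^{(1+\beta)/2}$ such that $L(-|t|^\beta)=\delta_0$ on $\R$. Since $1+\beta\le2$, the operator $L$ satisfies the maximum principle. Splitting a function with a cutoff, one sees that
\begin{equation}\label{eq:LG}
\|LG\|_{C^2([-\frac12,\frac12])}\le C\Big(\|G\|_{C^4([-\frac34,\frac34])}+\sup_{t\in\R}\frac{|G(t)|}{(1+|t|)^\beta}\Big).
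\end{equation}
The construction relies on the superlinear gain in the next lemma.

\begin{Lemma}\label{L:barrier}
Let $\eps>0$, $\eps'\ge0$, and let $m$ be a nonnegative measure on $\R$. Assume that $h\in C^0(\R)$ satisfies
$$
0\le h\le\eps\ \text{ on }\R~,\qquad h\le\eps'\ \text{ on }\supp m~,\qquad Lh=m-M\ \text{ in }(-\tfrac12,\tfrac12),
$$
where $M$ is continuous and $M(t)\ge t^2/2-\eps$. Then $h\le\eps'+C\eps^{3/2}$ on $[-\frac14,\frac14]$.
\end{Lemma}

\proof
Fix a smooth function $0\le\zeta\le1$, with $\zeta=0$ on $[-\frac14,\frac14]$ and $\zeta=1$ outside $(-\frac12,\frac12)$. Put $C_1=1+\|L\zeta\|_\infty$. Let $q=C_1\eps$ where $t^2\le2C_1\eps$, and $q=0$ elsewhere. Then
$$
M+\eps L\zeta+q\ge0\quad\text{in }(-\tfrac12,\tfrac12)~,\qquad\|q\|_{1}\le C\eps^{3/2}.
$$
Let $\Psi\in\widetilde H^{(1+\beta)/2}(-1,1)$ solve $L\Psi=q$ in $(-1,1)$. This space embeds into $C^0(\R)$, so testing with $\Psi$ gives $\|\Psi\|_\infty\le C\|q\|_1$. Moreover $\Psi\ge0$.

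The function $v=h-\eps\zeta-\Psi-\eps'$ is bounded and continuous. It satisfies $Lv\le0$ in the open set $U=(-\frac12,\frac12)\setminus\supp m$, and $v\le0$ outside $U$. By the maximum principle $v\le0$, and the conclusion follows.
\QED

\begin{Theorem}\label{T:cusp}
There is a local solution $(w,\nu)$ in $B_{1/2}$, with real analytic datum $P$, such that
$$
0\in\supp\nu~,\qquad w(0,z)\ge|z|^2\quad\text{for }|z|<1/2.
$$
If $s$ is an integer, then $\Delta^sP=0$.
\end{Theorem}

\proof
We work with the kernel $-|x|^\beta$, which only multiplies $\nu$ by a positive constant. We use one small parameter $\theta>0$, and we put
$$
\gamma=\beta/2~,\qquad\eta=\theta^{5/4}~,\qquad A=\theta^{-3(2-\beta)/\beta}.
$$
Constants $C$ do not depend on $\theta$. The number $\theta$ will be subject to finitely many smallness conditions, none of which depends on the scale. The proof is divided into four steps.

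\medskip\noindent
{\bf Step 1} {\em A family of local solutions.}

\medskip
Fix even functions $\sigma_0,\sigma_1\in C^\infty(\R)$ such that $\sigma_0=t^2$ and $\sigma_1=1$ on $[-\frac12,\frac12]$. We also require that $\sigma_0>0$ for $0<|t|<1$, that $\supp\sigma_0=[-1,1]$ and $\supp\sigma_1\subset(-1,1)$, and that $\int\sigma_0=1$, $\int\sigma_1=0$. For $|a|\le\theta$ put
$$
m_a=\sigma_0+a\sigma_1~,\qquad g_a=|\cdot|^\beta*m_a~,\qquad Q(z)=(A+1)|z|^2-|z|^4/16.
$$
For small $\theta$ we have $\int m_a^-\le C\theta^{3/2}$. Since $m_a=a+t^2$ on $[-\frac12,\frac12]$, the function $g_a$ is analytic in $(-\frac12,\frac12)$.

Let $\nu=\nu_a$ minimize
$$
-\iint|x-y|^\beta d\nu(x)d\nu(y)+2\int\big(g_a(t)+Q(z)\big)\,d\nu
$$
among probability measures on $D=[-1,1]\times\{|z|\le1\}$. The kernel $-|x|^\beta$ is strictly positive definite on signed measures of total mass zero. So $\nu_a$ is unique. Consequently it is even in $t$ and in $z$, and it is weakly continuous with respect to $a$. For some constant $c_a$, the Euler--Lagrange conditions read
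$$
w(x):=g_a(t)+Q(z)-c_a-\int|x-y|^\beta d\nu(y)\ge0\ \text{ on }D~,\qquad w=0\ \text{ on }\supp\nu.
$$
Thus we have a local solution in $B_{1/2}$, with analytic datum $P=g_a+Q-c_a$.

If $s$ is an integer, then $\beta=1$ and $g_a=g_a(0)+at^2+t^4/6$ for $|t|<\frac12$. So $P$ is a polynomial of degree four, and $\Delta^sP=0$ for $s\ge3$. For $s=2$ we have $n=3$ and $\Delta^2P=4-4=0$.

Next we put $\kappa(\tau,\rho)=(\tau^2+\rho^2)^{\beta/2}-|\tau|^\beta$. For $\tau\neq0$ one has
\begin{equation}\label{eq:kappa}
0\le\kappa\le\min\{\rho^\beta,\rho^2|\tau|^{\beta-2}\}~,\qquad|\partial_\tau^l\kappa|\le C\rho^\beta|\tau|^{-l}\quad(l\le4).
\end{equation}
Let $m$ be the projection of $\nu$ onto the $t$-axis. Define, for $t\in\R$,
$$
\f(t)=w(t,0)~,\qquad F(t)=\f(t)+\int\kappa(t-t',|z'|)\,d\nu(t',z').
$$
Then $F\ge\f\ge0$ on $[-1,1]$. Moreover
\begin{equation}\label{eq:F}
F=-|\cdot|^\beta*(m-m_a)-c_a~,\qquad LF=m-m_a.
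\end{equation}
The concavity of $r\mapsto r^{\beta/2}$ gives
$$
\frac12\sum_\pm\big(\tau^2+|z\pm z'|^2\big)^{\beta/2}-\big(\tau^2+|z'|^2\big)^{\beta/2}\le\kappa(\tau,|z|).
$$
Since $\nu$ is even in $z$, and $Q(z)\ge A|z|^2$ for $|z|\le1$, we infer that
\begin{equation}\label{eq:thick}
\f(t)+A|z|^2\le w(t,z)+\int\kappa(t-t',|z|)\,dm(t')\qquad\text{on }D.
\end{equation}

Finally, we localize $F$. Fix an even function $\chi\in C^\infty_0(-2,2)$, with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. For $i\ge1$ put $r_i=8^{-i}$, $\chi_i=\chi(\cdot/r_i)$ and
$$
h_i(t)=\chi_i(t)\f(t)+\int\chi_i(t')\,\kappa(t-t',|z'|)\,d\nu(t',z')~,\qquad M_i=m_a+L(F-h_i).
$$
Then $0\le h_{i+1}\le h_i$, and by (\ref{eq:F})
\begin{equation}\label{eq:hi}
Lh_i=m-M_i.
\end{equation}
For $|t|<r_i$ we have $F-h_i=\int(1-\chi_i(t'))\kappa(t-t',|z'|)\,d\nu$. Hence $M_i$ is smooth and even in $(-r_i,r_i)$. The weak continuity of $\nu_a$ shows that
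$$
\alpha_i(a):=M_i(0)
$$
is a continuous function of $a$.

\medskip\noindent
{\bf Claim.} {\em There are nested closed intervals $I_i\subset[-\theta,\theta]$ such that $\alpha_i$ takes the two values $\pm\theta r_i^{2+\gamma}$ at the endpoints of $I_i$, and for all $a\in I_i$
\begin{itemize}
\item[$(a_i)$] $|\alpha_i(a)|\le\theta r_i^{2+\gamma}$;
\item[$(b_i)$] $\f\le\eta\,r_i^{3+\beta+\gamma}$ on $[-2r_i,2r_i]$;
\item[$(c_i)$] $m([-2r_j,2r_j])\le8^3r_j^3$ for $1\le j\le i$;
\item[$(d_i)$] $|M_i''-2|\le(1-r_i^\gamma)/2$ on $[-r_i/2,r_i/2]$.
\end{itemize}}

\medskip\noindent
{\bf Step 2} {\em The Claim holds for $i=1$.}

\medskip
Let $(t,z)\in\supp\nu$. By (\ref{eq:kappa}) and (\ref{eq:thick}), $\f(t)+A|z|^2\le|z|^\beta$. By the choice of $A$, this gives $|z|^\beta\le\theta^3$ and $\f(t)\le\theta^3$. Thus $F\le2\theta^3$ on $\supp m$.

Put $F^*=\max_{[-1,1]}F$. The measure $m-m_a$ has total mass zero, so by (\ref{eq:F})
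$$
0\le\mathcal E:=-\iint|t-t'|^\beta d(m-m_a)\,d(m-m_a)=\int F\,d(m-m_a)\le2\theta^3+C\theta^{3/2}F^*.
$$
The Cauchy--Schwarz inequality for this quadratic form, applied to $m-m_a$ and $\delta_t-\delta_{t'}$, yields
$$
|F(t)-F(t')|^2\le2\mathcal E|t-t'|^\beta.
$$
Hence $F^*\le2\theta^3+C\mathcal E^{1/2}$. It follows that $\mathcal E\le C\theta^3$, and therefore
$$
|F(t)|\le C\theta^{3/2}(1+|t|)^{\beta/2}\quad\text{on }\R.
$$
This gives $(b_1)$, because $\theta^{3/2}=o(\eta)$. Condition $(c_1)$ holds since $m(\R)=1$.

We also get $h_1\le C\theta^{3/2}$. By (\ref{eq:kappa}), the derivatives of $F-h_1$ up to order four are bounded by $C\theta^3$ for $|t|\le3r_1/4$. So (\ref{eq:LG}), after rescaling, gives
$$
\|M_1-m_a\|_{C^2([-r_1/2,r_1/2])}\le C\theta^{3/2}.
$$
This proves $(d_1)$, and shows that $\alpha_1(\pm\theta)=\pm\theta+O(\theta^{3/2})$. The interval $I_1$ exists by continuity.

\medskip\noindent
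{\bf Step 3} {\em The inductive step.}

\medskip
Let $a\in I_i$ and write $r=r_i$. By $(c_i)$ we have $m([-R,R])\le CR^3$ for all $R\ge r$. In particular
$$
\int_{|t'|>4r}|t'|^{\beta-2}dm(t')\le C.
$$
Let $(t,z)\in\supp\nu$ with $|t|\le2r$. Then (\ref{eq:kappa}) and (\ref{eq:thick}) give
$$
\f(t)+A|z|^2\le Cr^3|z|^\beta+C|z|^2.
$$
As $A$ is large, we obtain $|z|^{2-\beta}\le Cr^3/A$. Since $3\beta/(2-\beta)\ge\beta+\gamma$, we arrive at
\begin{equation}\label{eq:width}
|z|^\beta\le C\theta^3r^{\beta+\gamma}~,\qquad\f(t)\le C\theta^3r^{3+\beta+\gamma}.
\end{equation}
Therefore
\begin{equation}\label{eq:moment}
\int\chi_i(t')|z'|^\beta d\nu(t',z')\le C\theta^3r^{3+\beta+\gamma}.
\end{equation}
Taking $(b_i)$ into account, we see that
\begin{equation}\label{eq:hbound}
h_i\le2\eta\,r^{3+\beta+\gamma}\ \text{ on }\R~,\qquad h_i\le C\theta^3r^{3+\beta+\gamma}\ \text{ on }\supp m.
\end{equation}
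In addition, $(a_i)$, $(d_i)$ and the evenness of $M_i$ imply that
\begin{equation}\label{eq:Mbound}
\tfrac34t^2-\theta r^{2+\gamma}\le M_i(t)\le\tfrac54t^2+\theta r^{2+\gamma}\qquad\text{for }|t|\le r/2.
\end{equation}

By (\ref{eq:hi}), (\ref{eq:hbound}) and (\ref{eq:Mbound}), Lemma \ref{L:barrier} applies to $h(t)=r^{-3-\beta}h_i(rt)$, with $M(t)=r^{-2}M_i(rt)$, $\eps=\theta r^\gamma$ and $\eps'=C\theta^3r^\gamma$. We get
$$
\f\le h_i\le C\theta^{3/2}r^{3+\beta+\gamma}\qquad\text{on }[-r/4,r/4]=[-2r_{i+1},2r_{i+1}].
$$
Thus $(b_{i+1})$ holds on $I_i$.

Next we test (\ref{eq:hi}) with $\chi(4t/r)$. Since $\|L[\chi(4\,\cdot/r)]\|_1=Cr^{-\beta}$, we find
$$
\Big|\int\chi(4t/r)\,dm-\int\chi(4t/r)M_i\,dt\Big|\le C\eta r^3.
$$
For small $\theta$, this inequality and (\ref{eq:Mbound}) yield
\begin{equation}\label{eq:mass}
m([-r/4,r/4])\le r^3~,\qquad m([-r/2,r/2])\ge\Big(\frac1{128}-C\theta\Big)r^3>0.
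\end{equation}
The first inequality gives $(c_{i+1})$ on $I_i$.

It remains to study $M_{i+1}-M_i=L(h_i-h_{i+1})$. The function $h_i-h_{i+1}$ is bounded by $2\eta r^{3+\beta+\gamma}$. For $|t|\le3r_{i+1}/4$ it coincides with
$$
\int(\chi_i-\chi_{i+1})(t')\,\kappa(t-t',|z'|)\,d\nu(t',z').
$$
By (\ref{eq:kappa}) and (\ref{eq:moment}), its derivative of order $l\le4$ is bounded there by $C\theta^3r^{3+\beta+\gamma-l}$. Rescaling (\ref{eq:LG}) we obtain
$$
|M_{i+1}-M_i|+r^2|M_{i+1}''-M_i''|\le C\eta\,r^{2+\gamma}\qquad\text{for }|t|\le r_{i+1}/2.
$$
So $(d_{i+1})$ holds on $I_i$, provided that $C\eta\le(1-8^{-\gamma})/2$. Moreover, at the endpoints of $I_i$ the function $\alpha_{i+1}$ has opposite signs, and
$$
|\alpha_{i+1}|\ge(\theta-C\eta)\,r^{2+\gamma}>\theta r_{i+1}^{2+\gamma}.
$$
By continuity we can choose $I_{i+1}\subset I_i$ with the required values at the endpoints, and such that $(a_{i+1})$ holds. The Claim is proved.

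\medskip\noindent
{\bf Step 4} {\em The limiting parameter.}

\medskip
Take $a\in\bigcap_iI_i$. By (\ref{eq:mass}) and (\ref{eq:width}), the support of $\nu$ contains points arbitrarily close to the origin. Thus $0\in\supp\nu$. We also have $m([-R,R])\le CR^3$ for all $R>0$, so that $\int|t'|^{\beta-2}dm\le C$. Using (\ref{eq:thick}) with $t=0$ and (\ref{eq:kappa}), we conclude that $w(0,z)\ge(A-C)|z|^2\ge|z|^2$.
\QED

\section{Proof of the main results}

If $\beta>2$, then $d<0$, and Theorems \ref{T:1} and \ref{T:2} follow from Remark \ref{R:low}. Also, $u$ is analytic outside $\supp\mu$. So in the next two proofs we assume that $\beta\le2$, and we argue near a point $x_0\in\supp\mu$.

We fix $B=B_{8r}(x_0)\Subset\Omega$ with $r\le1/100$. We let $\nu$, $h$, $w=u-\psi$ and $P=h-\psi$ be as in Lemma \ref{L:local}, and we put $V=k*\nu$. For $x\in B_r(x_0)$ we denote by $\bar x$ a point of $\supp\nu$ nearest to $x$. Then $\bar x\in B_{2r}(x_0)$, and
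\begin{equation}\label{eq:nearest}
|\bar x-x|\le|x-y|~,\qquad|\bar x-y|\le2|x-y|\qquad\text{for all }y\in\supp\nu.
\end{equation}

\bigskip\noindent
{\bf Proof of Theorem \ref{T:1}}\\
In $B_{4r}(x_0)$ we have $\Delta P\le\tilde g:=g+C$. We extend $\tilde g$ by zero outside this ball, and we fix $q$ with $\max\{1,n/2\}<q<p$.

Let $0<\rho<r$, and let $G_\rho$ be the Green function of $-\Delta$ in $B_\rho$ with pole at the origin. We write $v_\rho(x)$ for the mean of a function $v$ over $\partial B_\rho(x)$. Green's formula and H\"older's inequality give
$$
P_\rho(\bar x)-P(\bar x)\le\int_{B_\rho}G_\rho(\xi)\,\tilde g(\bar x+\xi)\,d\xi\le C\rho^2\Big(\rho^{-n}\int_{B_\rho(\bar x)}\tilde g^q\Big)^{1/q}.
$$
On the other hand, by (\ref{eq:k2}) with $E=\R^n$,
$$
\Phi(\bar x-y)-\Phi_\rho(\bar x-y)=\int_{B_\rho}G_\rho(\xi)\,(-\Delta\Phi)(\bar x-y+\xi)\,d\xi\ge c\rho^2k(|\bar x-y|+\rho).
$$
Since $w(\bar x)=0\le w_\rho(\bar x)$, we deduce that
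$$
\int k(|\bar x-y|+\rho)\,d\nu(y)\le C\Big(\rho^{-n}\int_{B_\rho(\bar x)}\tilde g^q\Big)^{1/q}.
$$
If $x\ne\bar x$, we choose $\rho=|x-\bar x|$ and use (\ref{eq:nearest}) and (\ref{eq:k1}). If $x=\bar x$, we let $\rho\to0$. In both cases
\begin{equation}\label{eq:V}
V(x)\le C\big(\mathcal M(\tilde g^q)(x)\big)^{1/q}\qquad\text{for all }x\in B_r(x_0),
\end{equation}
where $\mathcal M$ is the Hardy--Littlewood maximal operator. Thus $V\in L^p(B_r(x_0))$. Finally, $|D^2u|\le CV+|D^2h|$ by (\ref{eq:k1}), and the theorem is proved.
\QED

\bigskip\noindent
{\bf Proof of Theorem \ref{T:2}}\\
Now $V$ is bounded in $B_r(x_0)$, by (\ref{eq:V}). So $i)$ follows from Lemma \ref{L:diff}, and
$$
H:=D^2w=D^2\Phi*\nu+D^2P\qquad\text{at every point of }B_r(x_0).
$$
Points of $\supp\mu$ are minimum points for $w$. Hence $\nabla w=0$ and $H\ge0$ at these points. Put $E=\ker H(x_0)$, and recall that $d=\lfloor2-\beta\rfloor$.

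Assume first that $\dim E>2-\beta$. Let $\nu_\eps$ be the restriction of $\nu$ to $B_\eps(x_0)$. Put $V_\eps=k*\nu_\eps$ and $H_\eps=D^2\Phi*\nu_\eps$. Then $R_\eps=H-H_\eps$ is continuous at $x_0$. For $x\in\supp\nu\cap B_r(x_0)$, inequality (\ref{eq:k2}) gives
$$
cV_\eps(x)\le-\tr_EH_\eps(x)=\tr_ER_\eps(x)-\tr_EH(x)\le\tr_ER_\eps(x).
$$
As $x\to x_0$, the right-hand side tends to
$$
\tr_ER_\eps(x_0)=-\tr_EH_\eps(x_0)\le CV_\eps(x_0).
$$
For an arbitrary $x$ we have $V_\eps(x)\le CV_\eps(\bar x)$ by (\ref{eq:nearest}), and $\bar x\to x_0$ as $x\to x_0$. Since $|H_\eps|\le CV_\eps$, we obtain
$$
\limsup_{x\to x_0}|H(x)-H(x_0)|\le CV_\eps(x_0).
$$
The right-hand side tends to zero with $\eps$. So $H$ is continuous at $x_0$.

Next assume that $\dim E\le2-\beta$, and suppose by contradiction that $H$ is continuous at $x_0$. For $x,y\in\supp\mu$ tending to $x_0$ we have
$$
0=\nabla w(x)-\nabla w(y)=H(x_0)(x-y)+o(|x-y|).
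$$
Hence the orthogonal projection onto $E$ is bi-Lipschitz on $\supp\mu$ near $x_0$. This portion of $\supp\mu$ then has finite $\mathcal H^{2-\beta}$ measure. By $ii)$ in Lemma \ref{L:diff}, $\mu$ vanishes near $x_0$, which is impossible. Claim $ii)$ is proved.

To prove $iii)$, let $x\in\Sigma$. The differentiability of $\nabla w$ at $x$ gives
\begin{equation}\label{eq:tangent}
\operatorname{dist}\big(y-x,\ker H(x)\big)=o(|y-x|)\qquad\text{as }y\to x,\ y\in\supp\mu.
\end{equation}
If $\ker H(x)=\{0\}$, then $x$ is isolated in $\supp\mu$. This cannot happen, because $\mu$ has no atoms by Lemma \ref{L:diff}. Thus $\Sigma=\emptyset$ if $d\le0$.

If $d\ge1$, take a dense sequence $E_j$ of $d$-dimensional subspaces. By (\ref{eq:tangent}), $\Sigma$ is the union of the sets
$$
\Sigma_{j,l}=\big\{x\in\Sigma~|~\operatorname{dist}(y-x,E_j)\le\tfrac12|y-x|\ \text{ for all }y\in\Sigma\cap B_{1/l}(x)\big\},\qquad j,l\ge1.
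$$
Any subset of $\Sigma_{j,l}$ of diameter less than $1/l$ lies on a Lipschitz graph over $E_j$.
\QED

\bigskip\noindent
{\bf Proof of Theorem \ref{T:3}}\\
By translation and dilation, we are free to choose the ball $\Omega$. In the proofs of $i)$ and $ii)$ we put $N=\lceil2s-1\rceil$. Then $2\le N\le n$, $2s-1\le N<2s$ and $d=n-N+1$.

\medskip\noindent
$i)$ Take the local solution in $\R^N$ given by Theorem \ref{T:cusp}, and apply Lemma \ref{L:converse} with $\Omega=B_{1/4}$. We get an analytic obstacle, polyharmonic if $s$ is an integer, such that $0\in\supp\mu$. The Hessian of $u-\psi$ at the origin is positive definite in the $N-1$ variables $z$. So its kernel has dimension at most $d$, and $0\in\Sigma$ by Theorem \ref{T:2}.

\medskip
For $ii)$ and $iii)$ we glue together rescaled copies of a simple block. We work in $\R^N$ for $ii)$ and in $\R^n$ for $iii)$, and $\beta$, $\Phi$ refer to that space. Thus $0<\beta\le1$ in the first case and $1<\beta\le2$ in the second.

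Let $q$ be a nonnegative quadratic form. Let $\nu_\eps$ minimize
$$
\eps\iint\Phi(x-y)\,d\nu(x)d\nu(y)+2\int q\,d\nu
$$
among probability measures on $\overline B_1$. For a suitable constant $c_\eps$, the function $w_\eps=\eps\Phi*\nu_\eps+q-c_\eps$ is nonnegative on $\overline B_1$ and vanishes on $\supp\nu_\eps$. Comparing its values at the origin and on $\supp\nu_\eps$, we find
\begin{equation}\label{eq:block}
q(x)\le C\eps|x|^{\min\{\beta,1\}}\ \text{ on }\supp\nu_\eps~,\qquad|c_\eps|\le C\eps,
\end{equation}
where $C$ does not depend on $q$. We fix $\zeta\in C^\infty_0(B_1)$, with $0\le\zeta\le1$ and $\zeta=1$ on $B_{1/2}$.

\medskip\noindent
$ii)$ Take $q=|z|^2+\eps\Lambda t^2$, where $\Lambda$ is large and fixed, and $\eps\le1/\Lambda$. By (\ref{eq:block}), $\supp\nu_\eps\subset B_{1/4}$. Put $v_\eps=\zeta(w_\eps-|z|^2)$. Then $|z|^2+v_\eps$ is nonnegative in $\R^N$ and vanishes on $\supp\nu_\eps$. Moreover
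$$
v_\eps-\eps\Phi*\nu_\eps=\zeta(\eps\Lambda t^2-c_\eps)-(1-\zeta)\,\eps\Phi*\nu_\eps\longrightarrow0\qquad\text{in }C^\infty_{\rm loc}(\R^N),\ \text{ as }\eps\to0.
$$
Let $S\subset[-\frac12,\frac12]$ be a Cantor set of positive length, and let $(t_j-\ell_j,t_j+\ell_j)$ be the bounded components of $\R\setminus S$. Put
$$
w(x)=|z|^2+\sum_j\ell_j^2\,v_{\eps_j}\Big(\frac{x-(t_j,0)}{\ell_j}\Big),
$$
and let $\nu$ be the sum of the correspondingly rescaled measures $\eps_j\nu_{\eps_j}$. The terms of the series have disjoint supports. If $\eps_j\to0$ fast enough, then $\nu$ is finite and $w-\Phi*\nu$ is smooth. So $(w,\nu)$ is a local solution in $B_2$.

For $t\in S$ we have $(t,0)\in\supp\nu$, and $w(t,z)=|z|^2$ for all $z$. We apply Lemma \ref{L:converse} with $\Omega=B_1$. By Theorem \ref{T:2}, $\Sigma$ contains $(S\times\{0\}\times\R^{n-N})\cap\Omega$, which has positive $\mathcal H^d$ measure.

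\medskip\noindent
$iii)$ Take $q=|x|^2$. By (\ref{eq:block}), $\supp\nu_\eps\subset B_{C\eps}$. By Lemma \ref{L:converse}, Theorem \ref{T:2} and its proof, $w_\eps\in C^2(B_1)$ and $\nu_\eps$ has no atoms. Thus $w_\eps$ and $\nabla w_\eps$ vanish at two distinct points of $B_{C\eps}$. By Rolle's theorem, a pure second derivative of $w_\eps$ vanishes somewhere between them. On the other hand, for $|x|=\sqrt\eps$ we have
$$
|D^2w_\eps(x)-2I|\le C\eps\,k(\sqrt\eps/2)\longrightarrow0.
$$
Hence, for small $\eps$, the oscillation of $D^2w_\eps$ on $\overline B_{\sqrt\eps}$ is at least $1$.

Put $v_\eps=\zeta w_\eps\ge0$. The functions $v_\eps-\eps\Phi*\nu_\eps$ are bounded in $C^\infty_{\rm loc}(\R^n)$, uniformly for small $\eps$. Choose disjoint balls $B_{\ell_j}(x_j)\subset B_{1/2}\setminus\{0\}$ that accumulate only at the origin. Let
$$
w(x)=\sum_j\lambda_j\ell_j^2\,v_{\eps_j}\Big(\frac{x-x_j}{\ell_j}\Big),
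$$
and let $\nu$ be the corresponding sum of measures. We first choose $\lambda_j>0$ decaying so fast that $(w,\nu)$ is a local solution in $B_2$ with smooth datum, whatever the small numbers $\eps_j$ are. Then we choose $\eps_j$ so small that $\omega(2\ell_j\sqrt{\eps_j})\le\lambda_j/j$.

The oscillation of $D^2w$ on $\overline B_{\ell_j\sqrt{\eps_j}}(x_j)$ is at least $\lambda_j$. So no multiple of $\omega$ is a modulus of continuity for $D^2w$ on $B_{1/2}$. As we may assume that $\omega(r)\ge r$, the same is true for $D^2(w+\psi)$ whenever $\psi$ is smooth in $B_1$. Lemma \ref{L:converse} with $\Omega=B_1$ concludes the proof.
\QED

\small
\begin{thebibliography}{99}

\bibitem{Al} G. Aleksanyan, Regularity of the free boundary in the biharmonic obstacle problem, Calc. Var. Partial Differential Equations {\bf 58} (2019); arXiv:1603.06819.

\bibitem{BCLR} D. Balagu\'e, J. A. Carrillo, T. Laurent and G. Raoul, Dimensionality of local minimizers of the interaction energy, Arch. Ration. Mech. Anal. {\bf 209} (2013), 1055--1088.

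\bibitem{CF} L. A. Caffarelli and A. Friedman, The obstacle problem for the biharmonic operator, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) {\bf 6} (1979), 151--184.

\bibitem{CFT} L. A. Caffarelli, A. Friedman and A. Torelli, The two-obstacle problem for the biharmonic operator, Pacific J. Math. {\bf 103} (1982), 325--335.

\bibitem{CSS} L. A. Caffarelli, S. Salsa and L. Silvestre, Regularity estimates for the solution and the free boundary of the obstacle problem for the fractional Laplacian, Invent. Math. {\bf 171} (2008), 425--461.

\bibitem{DHP} D. Danielli, A. Haj Ali and A. Petrosyan, The obstacle problem for a higher order fractional Laplacian, Calc. Var. Partial Differential Equations {\bf 62} (2023); arXiv:2305.07201.

\bibitem{FR} X. Fern\'andez-Real, Existence of odd-frequency free boundary points in the Signorini problem, arXiv:2611.34456 (2026).

\bibitem{FRJ} X. Fern\'andez-Real and Y. Jhaveri, On the singular set in the thin obstacle problem: higher order blow-ups and the very thin obstacle problem, Anal. PDE {\bf 14} (2021), 1599--1669.

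\bibitem{Fr} J. Frehse, On the regularity of the solution of the biharmonic variational inequality, Manuscripta Math. {\bf 9} (1973), 91--103.

\bibitem{Ho} L. H\"ormander, {\it The analysis of linear partial differential operators I}, Springer, Berlin, 1983.

\bibitem{La} N. S. Landkof, {\it Foundations of modern potential theory}, Springer, Berlin, 1972.

\bibitem{MNS} R. Musina, A. I. Nazarov and K. Sreenadh, Variational inequalities for the fractional Laplacian, Potential Anal. {\bf 46} (2017), 485--498.

\bibitem{Ro} M. Rosenzweig, Commutators, mean-field, and supercritical mean-field limits for Coulomb/Riesz gases, arXiv:2603.02169 (2026).

\bibitem{Sc} B. Schild, A regularity result for polyharmonic variational inequalities with thin obstacles, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) {\bf 11} (1984), 87--122.

\bibitem{Sil} L. Silvestre, Regularity of the obstacle problem for a fractional power of the Laplace operator, Comm. Pure Appl. Math. {\bf 60} (2007), 67--112.

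\end{thebibliography}

\end{document}
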